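\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Hol}{\textnormal{H\"ol}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Multifractal Formalism for Cannon--Thurston Maps]{Multifractal Formalism for Cannon--Thurston Maps and Degenerate Kleinian Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimension spectrum of the pointwise H\"older exponents of the Cannon--Thurston map of an arbitrary Kleinian closed surface group. It is the Legendre transform of the Manhattan curve. Unless the group is quasi-Fuchsian, this curve has exactly one phase transition, which is of first order if and only if the group is geometrically finite. For the sphere-filling curves of fibred hyperbolic $3$-manifolds the transition has infinite order, and we compute its leading constant.
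\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Let $\Gamma$ be a torsion-free cocompact Fuchsian group. A discrete and faithful representation $\rho:\Gamma\to\mathrm{PSL}_2(\mathbb{C})$ is called a \emph{Kleinian surface group}. We use the ball models of $\HH^2$ and $\HH^3$, with origins $o$ and $o'$. The orbit map $\gamma o\mapsto\rho(\gamma)o'$ extends continuously to the boundary. The extension
\[
F:S^1\to S^2,\qquad F\circ\gamma=\rho(\gamma)\circ F\quad(\gamma\in\Gamma),
\]
is the \emph{Cannon--Thurston map} of $\rho$. Its existence was proved by Floyd (\cite{Fl}) for geometrically finite groups, by Cannon and Thurston (\cite{CT}) for fibres of closed hyperbolic $3$-manifolds, where $F$ fills the sphere, by Minsky (\cite{Min}) under bounded geometry, and by Mj (\cite{Mj1,Mj2}) in general.

This paper solves the problem of describing the pointwise regularity of $F$. If $\rho$ is quasi-Fuchsian, then $F$ conjugates two expanding conformal Markov maps (\cite{Bo}), and the answer is contained in the classical multifractal formalism (\cite{PW}). A multifractal analysis of growth rates in the presence of cusps is due to Kesseb\"ohmer and Stratmann (\cite{KS}). For geometrically infinite groups, Miyachi (\cite{Miy}) has estimated the global modulus of continuity under bounded geometry. There are also singularity theorems for measures pushed forward by $F$, going back to Tukia (\cite{Tu}) and recently obtained for fibres by Gadre, Maher, Pfaff and Uyanik (\cite{GMPU}) and by Hamenst\"adt (\cite{Ha}). To our knowledge, the H\"older spectrum has not been determined for any geometrically infinite group.

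\begin{defn}
For $x\in S^1$ and $r>0$ let $Q(x,r):=\sup\{|F(x')-F(x)|:|x'-x|\le r\}$. The \emph{pointwise H\"older exponent} of $F$ at $x$ is
\[
\Hol(F,x):=\liminf_{r\to0}\frac{\log Q(x,r)}{\log r}.
\]
We write $H(\alpha):=\{x:\Hol(F,x)=\alpha\}$, and $E(\alpha)$ for the set of $x\in H(\alpha)$ at which this lower limit is a limit.
\end{defn}

Equivalently, $\Hol(F,x)$ is the supremum of all $\alpha$ with $|F(x')-F(x)|=O(|x'-x|^\alpha)$ (see \cite[Lemma 5.1]{JS}).

Put $|\gamma|:=d(o,\gamma o)$ and $|\gamma|_\rho:=d(o',\rho(\gamma)o')$, and let $\delta$ be the critical exponent of $\rho(\Gamma)$. The \emph{free energy function} and its Legendre transform are
\[
\theta(s):=\inf\Bigl\{t\in\R:\sum_{\gamma\in\Gamma}\e^{-s|\gamma|_\rho-t|\gamma|}<\infty\Bigr\},\qquad
f(\alpha):=\inf_{s\in\R}\{\theta(s)+s\alpha\}.
\]
The graph of $\theta$ is the Manhattan curve of Burger (\cite{Bu}). We set $\alpha_+:=\lim_{s\to\infty}\theta(-s)/s$. Since the quasi-Fuchsian case is classical, \emph{we assume throughout that $\rho$ is not quasi-Fuchsian}. Nothing is assumed about parabolic elements or the injectivity radius. Our first main result is the following.

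\begin{thm}[Theorem \ref{thm:mf}]\label{thm:A}
We have $H(\alpha)=\varnothing$ for $\alpha>\alpha_+$, and the following holds.
\begin{enumerate}
\item $\dim_H H(0)=0$, and for each $\alpha\in(0,\alpha_+)$,
\[
\dim_H H(\alpha)=\dim_H E(\alpha)=f(\alpha)>0,\qquad \dim_H F(H(\alpha))=f(\alpha)/\alpha .
\]
\item If $\rho$ is geometrically infinite, then $f$ is real analytic on $(0,\alpha_+)$, where it satisfies $f''<0$ and $f(\alpha)<2\alpha$.
\item If $\rho$ is geometrically finite, then there is $\alpha_*\in(0,\alpha_+)$ such that $f(\alpha)=\delta\alpha$ on $[0,\alpha_*]$, while $f$ is real analytic with $f''<0$ on $(\alpha_*,\alpha_+)$.
\item Lebesgue almost every point belongs to $E(\alpha_0)$, where $\alpha_0:=-\theta'(0)$. The image of Lebesgue measure under $F$ has Hausdorff dimension $1/\alpha_0$, and $1/\alpha_0<\delta$.
\end{enumerate}
\end{thm}

For sphere-filling curves we obtain a strong form of singularity.

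\begin{cor}\label{cor:peano}
Suppose that $F(S^1)=S^2$. Then $F$ maps a set of full length onto a set of Hausdorff dimension less than two, and a set of Hausdorff dimension zero onto a set of full area.
\end{cor}

The shape of the spectrum is derived from our second main result.

\begin{thm}[Theorems \ref{thm:analytic} and \ref{thm:order}]\label{thm:B}
The function $\theta$ is real analytic with $\theta''>0$ on $(-\infty,\delta)$, and it vanishes on $[\delta,\infty)$. It is differentiable at $\delta$ if and only if $\rho$ is geometrically infinite.
\end{thm}

\begin{rem*}
Manhattan curves are known to be analytic for convex cocompact and cusped quasi-Fuchsian pairs (\cite{Sh,BCK}), and $C^1$ for pairs of hyperbolic metrics quasi-isometric to word metrics (\cite{CaT}) and for relatively Anosov groups (\cite{RW,KOZ}). The local result of \cite{KOZ} for transverse groups does not cover our pair, because $F$ is not injective. Theorems \ref{thm:A} and \ref{thm:B} are Kleinian counterparts of results on non-hyperbolic rational maps in \cite{GPR,PRL}. The linear piece in Theorem \ref{thm:A} (3) is the analogue of the phase transition found in \cite{KS}. For related work on freezing transitions of matrix products see \cite{Ru,MQ}, and for currents of zero length see \cite{MW}.
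\end{rem*}

For the original examples of Cannon and Thurston we can describe the transition precisely. Let $M_0$ be a closed hyperbolic $3$-manifold which fibres over the circle, with monodromy of stretch factor $\lambda>1$. Let $dz$ be the harmonic $1$-form representing the primitive integral class of the fibration.

\begin{thm}[Section \ref{sec:fibre}]\label{thm:C}
Let $\rho(\Gamma)$ be the fibre subgroup of $\pi_1(M_0)$, and put
\[
\kappa:=\frac{\pi^2(\log\lambda)^2\,\Vert dz\Vert^2_{L^2(M_0)}}{8\vol(M_0)}.
\]
Then, as $\epsilon\downarrow0$ and $\alpha\downarrow0$,
\[
\theta(2-\epsilon)=\exp\Bigl(-(1+o(1))\sqrt{\kappa/\epsilon}\Bigr),\qquad
f(\alpha)=2\alpha-(\kappa+o(1))\frac{\alpha}{(\log\alpha)^2}.
\]
\end{thm}

The paper is arranged as follows. In Section \ref{sec:prel} we show that $|\gamma|_\rho$ is an ergodic sum of a continuous potential, up to a sublinear error. In Section \ref{sec:thermo} we find cylinders on which the induced potential is H\"older continuous, and we prove Theorem \ref{thm:B}. Theorem \ref{thm:A} is proved in Section \ref{sec:mf}, and Theorem \ref{thm:C} in Section \ref{sec:fibre}. Section \ref{sec:ex} contains examples.

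\section{Preliminaries}\label{sec:prel}

The letters $C$ and $c$ denote positive constants which may change from line to line. Let $(x|y)_p$ be the Gromov product on $\HH^3\cup S^2$. We shall use the standard facts
\begin{equation}\label{eq:hyp}
(x|x'')_p\ge\min\{(x|x')_p,(x'|x'')_p\}-1,\qquad 0\le d(p,[x,x'])-(x|x')_p\le C,
\end{equation}
and, for $\xi\in S^2$,
\begin{equation}\label{eq:bus}
\e^{-(x|\xi)_{o'}}=\frac{|x-\xi|}{1+|x|},\qquad
b_\xi(p,q):=\lim_{x\to\xi}\bigl(d(p,x)-d(q,x)\bigr)=d(p,q)-2(p|\xi)_q .
\end{equation}
The same notation is used in $\HH^2$.

We code $\Gamma$ as in \cite{BS,Se}. There are an irreducible one-sided subshift of finite type $(\Sigma,\sigma)$ and labels $g_a\in\Gamma$ of its letters with the following properties, where $g_w:=g_{w_1}\cdots g_{w_n}$. (All words are assumed admissible.)
\begin{enumerate}
\item[(C1)] The paths $k\mapsto g_{w_1\dots w_k}o$ are quasi-geodesics with uniform constants.
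\item[(C2)] The map $w\mapsto g_w$ has bounded multiplicity, and every point of $\HH^2$ is within bounded distance of some $g_wo$.
\end{enumerate}
For $\omega\in\Sigma$ we write $g_n=g_n(\omega):=g_{\omega_1\dots\omega_n}$ and $y_n=y_n(\omega):=\rho(g_n)o'$, with $y_0=o'$. The map $\pi(\omega):=\lim_ng_no$ is a H\"older continuous surjection onto $S^1$. The points $g_no$ stay within bounded distance of the ray $[o,\pi\omega)$, and $\diam\pi[w]\le C\e^{-|g_w|}$ for every cylinder $[w]$. Let $n_T(\omega)$ be the first $n$ with $|g_n|\ge T$. Then we also have:
\begin{enumerate}
\item[(C3)] If $|\pi\omega-x|\le\e^{-T}$, then $g_{n_T(\omega)}o$ is within bounded distance of the point of $[o,x)$ at distance $T$ from $o$.
\end{enumerate}

Fix $K$ with $d(y_n,y_{n+1})\le K$ for all $\omega$ and $n$. The nearest point projection $P$ onto a geodesic segment $\ell\subset\HH^3$ contracts by the factor $1/\cosh d(\cdot,\ell)$. Hence, for $R\ge K$,
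\begin{equation}\label{eq:proj}
d(y_n,\ell)\ge R\quad\Longrightarrow\quad d(Py_n,Py_{n+1})\le2K\e^{K-R}.
\end{equation}

The next lemma is a version of Mitra's criterion (\cite{Mit}).

\begin{lem}\label{lem:mitra}
For every $R>0$ there is $N(R)\in\N$ such that $(y_i|y_j)_{y_k}\ge R$ for all $\omega\in\Sigma$, whenever $k+N(R)\le i\le j$ or $j\le i\le k-N(R)$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $|i-k|\to\infty$. By (C1), along a subsequence the points $g_k^{-1}g_io$ and $g_k^{-1}g_jo$ converge to a common point $x\in S^1$. Their images under the orbit map both converge to $F(x)$. So the Gromov product of these images at $o'$, which equals $(y_i|y_j)_{y_k}$, tends to infinity. This is a contradiction.
\end{proof}

The paths $(y_n)$ are not quasi-geodesics, but they backtrack only sublinearly.

\begin{lem}\label{lem:back}
There is a non-decreasing sequence $\beta_n=o(n)$ such that $(o'|F\pi\omega)_{y_n}\le\beta_n$ for all $\omega\in\Sigma$ and $n\in\N$.
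\end{lem}

\begin{proof}
Let $j\ge n$ and $R\ge K$, and let $P$ be the projection onto $\ell:=[y_n,y_j]$. By Lemma \ref{lem:mitra} and \eqref{eq:hyp}, $d(y_k,\ell)\ge R$ for $k\le n-N(R)$. Thus \eqref{eq:proj} gives
\[
d(Py_0,y_n)\le2K\e^{K-R}n+KN(R).
\]
Since $d(y_0,y_j)\ge d(y_0,Py_0)+d(Py_0,y_j)-C$, we have $(y_0|y_j)_{y_n}\le d(Py_0,y_n)+C$. Now let $j\to\infty$, and note that $R$ is arbitrary.
\end{proof}

We define two potentials on $\Sigma$ by
\[
\zeta(\omega):=b_{\pi\omega}(o,g_1o),\qquad\psi(\omega):=b_{F\pi\omega}(o',y_1).
\]
Here $\zeta$ is H\"older continuous and $\psi$ is continuous. By equivariance, the Birkhoff sum $S_n\psi(\omega)$ equals $b_{F\pi\omega}(o',y_n)$, and similarly for $\zeta$. Therefore, uniformly in $\omega$,
\begin{equation}\label{eq:sums}
S_n\zeta=|g_n|+O(1),\qquad S_n\psi=|g_n|_\rho-2(o'|F\pi\omega)_{y_n}=|g_n|_\rho+o(n).
\end{equation}
Lemma \ref{lem:back} also gives
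\begin{equation}\label{eq:diam}
(y_n|F\pi\omega)_{o'}\ge|g_n|_\rho-\beta_n,\qquad\diam F\pi[\omega_1\dots\omega_n]\le C\e^{-|g_n|_\rho+\beta_n}.
\end{equation}

Finally, let $M:=\HH^3/\rho(\Gamma)$. This manifold has infinite volume. We denote the non-negative Laplacian by $\Delta$. On $\HH^3$, the kernels of $\e^{-\tau\Delta}$ and of $(\Delta-s(2-s))^{-1}$, $s>1$, are the following functions of the distance $r$:
\begin{equation}\label{eq:kernels}
k_\tau=\frac{1}{(4\pi\tau)^{3/2}}\frac{r}{\sinh r}\,\e^{-\tau-r^2/4\tau},\qquad
G_s=\frac{\e^{-(s-1)r}}{4\pi\sinh r}.
\end{equation}

\section{Thermodynamic formalism for Kleinian surface groups}\label{sec:thermo}

\subsection{The free energy function}
Let $m$ be a $\sigma$-invariant probability measure with entropy $h(m)$. By (C1) and \eqref{eq:sums} we have $\int\psi\,dm\ge0$ and $\int\zeta\,dm\ge c_0$, for some $c_0>0$ independent of $m$. We put
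\[
a(m):=\frac{\int\psi\,dm}{\int\zeta\,dm},\qquad D(m):=\frac{h(m)}{\int\zeta\,dm}.
\]
By (C2) and \eqref{eq:sums}, the series defining $\theta$ converges if the topological pressure of $-s\psi-t\zeta$ is negative, and diverges if it is positive. The variational principle and upper semicontinuity of entropy (\cite{Wa}) yield
\begin{equation}\label{eq:var}
\theta(s)=\max_m\,\{D(m)-s\,a(m)\}.
\end{equation}
So $\theta$ is convex and non-increasing, and $\alpha_+=\max_ma(m)$. Since $\theta(0)=1$, we have $0\le D\le1$. The maximisers in \eqref{eq:var} are the equilibrium states of $\varphi_s:=-s\psi-\theta(s)\zeta$, a potential of zero pressure. If $\theta'(s)$ exists, then they satisfy $a(m)=-\theta'(s)$.

For $L>0$ let $\Gamma_L:=\{\gamma\in\Gamma:|\gamma|\le L|\gamma|_\rho\}$. It is immediate from the definition of $\theta$ that
\begin{equation}\label{eq:restricted}
\sum_{\gamma\in\Gamma_L}\e^{-u|\gamma|_\rho}=\infty\quad\Longrightarrow\quad\theta(s)\ge\frac{u-s}{L}\quad\text{for all }s<u.
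\end{equation}

\begin{lem}\label{lem:theta}
We have $\theta>0$ on $(-\infty,\delta)$ and $\theta=0$ on $[\delta,\infty)$. For $s<\delta$, every equilibrium state $m$ of $\varphi_s$ satisfies $\int\psi\,dm>0$.
\end{lem}

\begin{proof}
Since $|\gamma|_\rho\le C|\gamma|$, we have $\theta(\delta)\le0$. As $\rho$ is not quasi-Fuchsian, there are $\gamma_k$ with $|\gamma_k|\to\infty$ and $|\gamma_k|_\rho=o(|\gamma_k|)$. Hence $\theta\ge0$ everywhere.

Let $0<u<\delta$. By the theorem of Bishop and Jones (\cite{BJ}, see also \cite{St}), the endpoints of the rays from $o'$ which remain at bounded distance from $\rho(\Gamma)o'$ form a set of dimension $\delta$. So for some $R$, the rays which remain within distance $R$ of the orbit end in a set of dimension greater than $u$. Along such a ray choose nearby orbit points $\rho(\gamma_n)o'$ at integer times $n$. By discreteness the elements $\gamma_n^{-1}\gamma_{n+1}$ lie in a finite set depending only on $R$. Hence $\gamma_n\in\Gamma_L$ for large $n$, with $L=L(R)$. The shadow of the $R$-ball about $\rho(\gamma)o'$ has diameter $O(\e^{-|\gamma|_\rho})$, so the series in \eqref{eq:restricted} must diverge. Thus $\theta>0$ on $(-\infty,\delta)$.

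Finally, $\theta(\delta)=0$ implies $D(m)\le\delta a(m)$ for all $m$. An equilibrium state of $\varphi_s$ therefore satisfies $(\delta-s)a(m)\ge\theta(s)>0$.
\end{proof}

\subsection{Separating words and inducing}

\begin{defn}
A non-empty word $v$ is \emph{separating} if there is $C_v\ge0$ such that
\[
|g_{uw}|_\rho\ge|g_u|_\rho+|g_w|_\rho-C_v
\]
for every word $uw$ in which $w$ begins with $v$.
\end{defn}

\begin{lem}\label{lem:sep}
If $m$ is ergodic and $\int\psi\,dm>0$, then $m[v]>0$ for some separating word $v$.
\end{lem}

\begin{proof}
By \eqref{eq:sums} there are $\eta>0$ and $\omega$ in the support of $m$ such that $|g_n|_\rho\ge\eta n$ for large $n$. Choose $R\ge K$ with $2K\e^{K-R}\le\eta/2$, and let $N:=N(R+5)$. If all $y_i$ with $N\le i\le n-N$ were at distance at least $R$ from $[y_0,y_n]$, then \eqref{eq:proj} would give $\eta n\le\eta n/2+2NK$. So for large $n$ there is such an $i$ with $(y_0|y_n)_{y_i}\le R$. Let $v:=\omega_{i-N+1}\dots\omega_{i+N}$. Then $m[v]>0$.

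Let $uw$ be a word in which $w$ begins with $v$. Translate its path by an element of $\rho(\Gamma)$ so that this copy of $v$ runs through $y_{i-N},\dots,y_{i+N}$. Denote the endpoints of the translated path by $y^-$ and $y^+$. By Lemma \ref{lem:mitra}, the four products
\[
(y_0|y_{i-N})_{y_i},\quad(y_{i-N}|y^-)_{y_i},\quad(y^+|y_{i+N})_{y_i},\quad(y_{i+N}|y_n)_{y_i}
\]
are at least $R+5$. Applying \eqref{eq:hyp} four times, we get $R\ge\min\{R+5,(y^-|y^+)_{y_i}\}-4$. Hence $(y^-|y^+)_{y_i}\le R+4$, and $v$ is separating with $C_v=2(R+4+NK)$.
\end{proof}

Fix a separating word $v$. Let $U$ be the set of its return words, that is, of the words $u$ such that $uv$ begins with $v$ and contains $v$ exactly twice. Concatenation identifies the full shift $U^{\N}$ with the first return map on the set of points of $[v]$ which return infinitely often. Let $\tau$ be the return time, and write $\hat\varphi:=S_\tau\varphi$ for a function $\varphi$ on $\Sigma$. By \eqref{eq:sums} and the definition of $C_v$,
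\begin{equation}\label{eq:return}
\sigma^n\omega\in[v]\quad\Longrightarrow\quad2(o'|F\pi\omega)_{y_n}=|g_n|_\rho-S_n\psi(\omega)\le C_v .
\end{equation}
We call a function on $U^{\N}$ \emph{H\"older} if its oscillation on cylinders of length $j\ge1$ is at most $C\e^{-cj}$.

\begin{lem}\label{lem:holder}
The functions $\hat\zeta$ and $\hat\psi$ are H\"older, and $|\hat\zeta|+|\hat\psi|\le C\tau$.
\end{lem}

\begin{proof}
Only the H\"older property of $\hat\psi$ needs proof. By discreteness there is $N$, at least the length of $v$, such that $|g_w|_\rho\ge C_v+1$ for all words $w$ of length at least $N$. Splitting off $N$ return words at a time, we obtain $|g_{u_1\dots u_j}|_\rho\ge\lfloor j/N\rfloor$ for all $u_1,\dots,u_j\in U$.

Suppose that $\omega$ and $\omega'$ begin with the same return words $u_0,\dots,u_j$. Put $\xi:=F\pi\sigma^\tau\omega$, $\xi':=F\pi\sigma^\tau\omega'$ and $p:=\rho(g_{u_0})^{-1}o'$. By \eqref{eq:return}, the Gromov products at $o'$ of $\xi$ and $\xi'$ with $\rho(g_{u_1\dots u_j})o'$ are at least $\lfloor j/N\rfloor-C_v$. Hence $|\xi-\xi'|\le C\e^{-j/N}$. Again by \eqref{eq:return}, $(p|\xi)_{o'}$ and $(p|\xi')_{o'}$ are at most $C_v$, so $|p-\xi|$ and $|p-\xi'|$ are at least $\e^{-C_v}$. Now \eqref{eq:bus} gives
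\[
|\hat\psi(\omega)-\hat\psi(\omega')|=|b_\xi(p,o')-b_{\xi'}(p,o')|=2\Bigl|\log\frac{|p-\xi|}{|p-\xi'|}\Bigr|\le C\e^{-j/N}.\qedhere
\]
\end{proof}

For a H\"older function $\phi$ on $U^{\N}$, let $Z_j(\phi)$ be the sum over all cylinders of length $j$ of the supremum of $\exp S_j\phi$. Its pressure is $\mathcal P(\phi):=\inf_jj^{-1}\log Z_j(\phi)$. We use the following facts from \cite[Chapter 2 and Lemma 4.8.8]{MU} and \cite{BuS}.
\begin{enumerate}
\item[(T1)] $\mathcal P(\phi)$ is the supremum of $h(\nu)+\int\phi\,d\nu$ over the invariant $\nu$ for which $\phi$ is integrable. It suffices to take measures carried by finite subalphabets.
\item[(T2)] If $\mathcal P(\phi)<\infty$, then a measure attaining this supremum is the Gibbs state of $\phi$, and so charges every cylinder.
\item[(T3)] If $\mathcal P(a_1\phi_1+a_2\phi_2)$ is finite on an open set of pairs $(a_1,a_2)$, then it is real analytic there. Its first and second derivatives in a direction $\phi$ are the mean and the asymptotic variance of $\phi$ for the Gibbs state. If both vanish, then the Birkhoff sums of $\phi$ are uniformly bounded.
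\end{enumerate}

\begin{thm}\label{thm:analytic}
On $(-\infty,\delta)$, the function $\theta$ is real analytic and $\theta''>0$.
\end{thm}

\begin{proof}
Let $s<\delta$ and let $m$ be an ergodic equilibrium state of $\varphi_s$. By Lemmas \ref{lem:theta} and \ref{lem:sep} there are separating words $v$ with $m[v]>0$. Take any such $v$. By (T1) and the formulae of Abramov and Kac, we have $\mathcal P(\hat\varphi_s)\le0$, while the induced measure $\hat m$ satisfies $h(\hat m)+\int\hat\varphi_s\,d\hat m=0$. Thus
\begin{equation}\label{eq:zero}
\mathcal P(-s\hat\psi-\theta(s)\hat\zeta)=0,
\end{equation}
and $\hat m$ charges every cylinder by (T2). Since $\Sigma$ is irreducible, $m$ has full support. This applies to all ergodic equilibrium states for all $s<\delta$. We may therefore fix one separating word $v$, and \eqref{eq:zero} holds for all $s<\delta$.

We claim that
\[
\limsup_{n\to\infty}\frac1n\log\sum_{u\in U\text{ of length }n}\ \sup_{[uv]}\e^{S_n\varphi_s}<0 .
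\]
Otherwise, the construction in the proof of the variational principle (\cite[Theorem 9.10]{Wa}), applied to maximising points of these cylinders, gives an invariant measure $m'$ with $h(m')+\int\varphi_s\,dm'\ge0$. The orbit segments used visit $[v]$ only once, so $m'[v]=0$. Almost every ergodic component of $m'$ is then an equilibrium state without full support, which is impossible.

By the claim and Lemma \ref{lem:holder}, $\mathcal P(-s'\hat\psi-t\hat\zeta)$ is finite for $(s',t)$ near $(s,\theta(s))$. By (T3) it is real analytic there, and its $t$-derivative at $(s,\theta(s))$ is $-\int\hat\zeta\,d\hat m<0$. The implicit function theorem and \eqref{eq:zero} show that $\theta$ is real analytic.

Differentiating \eqref{eq:zero} twice, we see that $\hat\psi+\theta'(s)\hat\zeta$ has mean zero and asymptotic variance $\theta''(s)\int\hat\zeta\,d\hat m$. Suppose that $\theta''(s)=0$. Then (T3) and \eqref{eq:return} give $|g_w|_\rho=-\theta'(s)|g_w|+O(1)$ for all concatenations $w$ of return words. Any word becomes such a concatenation after adding boundedly many letters at each end. By (C2) it follows that $|\gamma|_\rho=-\theta'(s)|\gamma|+O(1)$ on $\Gamma$. As $\theta'(s)<0$ by Lemma \ref{lem:theta} and convexity, $\rho$ is quasi-Fuchsian, contrary to our assumption.
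\end{proof}

\subsection{The phase transition}
Put $\alpha_*:=-\lim_{s\uparrow\delta}\theta'(s)$. Then $\theta$ is differentiable at $\delta$ if and only if $\alpha_*=0$.

\begin{thm}\label{thm:order}
We have $\alpha_*=0$ if and only if $\rho$ is geometrically infinite.
\end{thm}

\begin{proof}
First let $\rho$ be geometrically infinite, so that $\delta=2$ (\cite{Ca,BJ}). Suppose that $\alpha_*>0$. A weak limit $m$ of equilibrium states of $\varphi_s$, as $s\uparrow2$, satisfies $h(m)\ge2\int\psi\,dm>0$. Since $h\le2\int\psi$ for all invariant measures, we may pass to an ergodic component with $h(m)=2\int\psi\,dm>0$. Induce on a separating word charged by $m$, and put $I:=\int\hat\psi\,d\hat m\in(0,\infty)$. By (T1), $\mathcal P(-(2+\epsilon)\hat\psi)\ge-\epsilon I$. Distinct sequences of return words have distinct concatenations. So (C2) and \eqref{eq:return} give, for $0<\epsilon<1$,
\[
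\sum_{\gamma\in\Gamma}\e^{-(2+\epsilon)|\gamma|_\rho}\ge c\sum_{j\ge1}Z_j(-(2+\epsilon)\hat\psi)\ge c\sum_{j\ge1}\e^{-\epsilon Ij}\ge\frac{c}{\epsilon}.
\]
Let $\phi\ge0$ be a non-zero continuous function on $M$ with compact support. Since $G_s\ge\e^{-sr}/2\pi$, we deduce that
\[
\epsilon(2+\epsilon)\bigl\langle(\Delta+\epsilon(2+\epsilon))^{-1}\phi,\phi\bigr\rangle\ge c .
\]
By the spectral theorem, the left-hand side converges, as $\epsilon\downarrow0$, to the squared norm of the projection of $\phi$ onto $\ker\Delta\subset L^2(M)$. This kernel is trivial, because $M$ is complete and has infinite volume. This contradiction shows that $\alpha_*=0$.

Now let $\rho$ be geometrically finite. The limit set $F(S^1)$ is connected, and it is not a circle since $\rho$ is not quasi-Fuchsian. Its dimension, which is $\delta$, therefore exceeds $1$ (\cite{BJ,Su}). All cusps have rank one, as $\Gamma$ does not contain $\mathbb Z^2$. Let $\mu$ be the Bowen--Margulis--Sullivan probability measure on $T^1M$, which is ergodic (\cite{Su}), and let $\varrho$ be the distance in $M$ to the projection of $o'$. It is known that $\mu\{\varrho>T\}=O(\e^{-(2\delta-1)T})$ (see \cite{KO}). Hence $\int\e^{\varrho}d\mu<\infty$.

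Push a path in the convex core out of fixed cusp neighbourhoods, along the geodesics issuing from the cusps. This multiplies length locally by at most $C\e^{\varrho}$. Since the parabolic points are bounded, the new path lies in a fixed compact subset of $M$. By discreteness, a path of length $l$ in this compact set, closed up by paths of bounded length, represents an element $\gamma$ with $|\gamma|\le C(l+1)$.

Consider a lift of a $\mu$-typical geodesic. For a fixed large $R$ there are arbitrarily large times $T$ at which it is within distance $R$ of some $\rho(\gamma)o'$. At such times
\[
|\gamma|_\rho=T+O(1),\qquad|\gamma|\le C\int_0^T\e^{\varrho}\,dt+O(1),
\]
where only the error terms depend on the lift. By the ergodic theorem, these $\gamma$ eventually belong to $\Gamma_L$, with $L:=2C\int\e^\varrho d\mu$. So almost every point for the Patterson measure lies in the shadows of infinitely many $(R+1)$-balls about points of $\rho(\Gamma_L)o'$. These shadows have measure $O(\e^{-\delta|\gamma|_\rho})$ by Sullivan's shadow lemma. The Borel--Cantelli lemma shows that \eqref{eq:restricted} applies with $u=\delta$, whence $\alpha_*\ge1/L$.
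\end{proof}

Together with Lemma \ref{lem:theta}, the last two theorems prove Theorem \ref{thm:B}.

\section{Multifractal Formalism}\label{sec:mf}

We first express the oscillation of $F$ by ergodic sums. The lower estimate, which combines the functional equation with compactness, follows Jaerisch and Sumi (\cite[Lemma 5.2]{JS}).

\begin{lem}\label{lem:Q}
For every $\omega\in\Sigma$ and $x=\pi\omega$ we have
\[
\liminf_{r\to0}\frac{\log Q(x,r)}{\log r}=\liminf_{n\to\infty}\frac{|g_n|_\rho}{|g_n|}=\liminf_{n\to\infty}\frac{S_n\psi(\omega)}{S_n\zeta(\omega)},
\]
and the same holds for the upper limits.
\end{lem}

\begin{proof}
Let $r_n:=\e^{-|g_n|}$. Since $\log r_{n+1}/\log r_n\to1$ and $Q$ is monotone in $r$, by \eqref{eq:sums} it is enough to show that $\log Q(x,r_n)=-|g_n|_\rho+o(n)$.

The map $F$ is not constant on any open arc, since finitely many $\Gamma$-translates of the arc cover $S^1$. By compactness, arcs of length at least $c$ have images of diameter at least some $c'>0$. As $g_no$ is close to $[o,x)$, the map $g_n^{-1}$ sends the arc $\{x':|x'-x|\le r_n\}$ onto an arc of length at least $c$. We have $F=\rho(g_n)\circ F\circ g_n^{-1}$, and $\rho(g_n)$ multiplies chordal distances by at least $\e^{-|g_n|_\rho}$. Hence $Q(x,r_n)\ge\frac12c'\e^{-|g_n|_\rho}$.

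Conversely, let $x'=\pi\omega'$ with $|x'-x|\le r_n$. By (C1) and (C3) there is $n'\le Cn$ such that $g_n(\omega)^{-1}g_{n'}(\omega')$ belongs to a fixed finite set. Thus $d(y_n(\omega),y_{n'}(\omega'))\le C$. Applying \eqref{eq:diam} to $\omega$ and $\omega'$, and then \eqref{eq:hyp}, we get $(Fx|Fx')_{o'}\ge|g_n|_\rho-o(n)$ uniformly in $x'$. By \eqref{eq:bus} this is the required upper estimate.
\end{proof}

\begin{lem}\label{lem:dim}
Let $m$ be ergodic and let $A\subset\Sigma$ be a Borel set with $m(A)>0$. Then $\dim_H\pi(A)\ge D(m)$. If $a(m)>0$, then $\dim_HF\pi(A)\ge D(m)/a(m)$.
\end{lem}

\begin{proof}
By Egorov's theorem we may assume that $S_n\zeta/n$, $S_n\psi/n$ and $-n^{-1}\log m[\omega_1\dots\omega_n]$ converge uniformly on $A$, to $\int\zeta\,dm$, $\int\psi\,dm$ and $h(m)$. By (C2) and (C3), the set of $\omega\in A$ with $|\pi\omega-x|\le\e^{-T}$ is covered by boundedly many cylinders of measure $\e^{-D(m)T+o(T)}$. The mass distribution principle gives the first assertion.

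For the second, let $\xi\in S^2$ and $n:=\lfloor T/\int\psi\,dm\rfloor$. Suppose that $\omega\in A$ and $|F\pi\omega-\xi|\le\e^{-T}$. Then $|g_n|_\rho=T+o(T)$, and by \eqref{eq:diam} the point $y_n$ is within distance $o(T)$ of the point of $[o',\xi)$ at distance $T$ from $o'$. By discreteness, a ball of radius $o(T)$ contains at most $\e^{o(T)}$ orbit points. So these $\omega$ lie in at most $\e^{o(T)}$ cylinders of length $n$, each of measure $\e^{-nh(m)+o(T)}$. We conclude as before.
\end{proof}

The proof of the next theorem uses standard arguments for continuous potentials (cf.\ \cite{FLW}).

\begin{thm}\label{thm:mf}
The assertions of Theorem \ref{thm:A} hold. Moreover, for $\alpha\in(0,\alpha_+)$,
\begin{equation}\label{eq:image}
\dim_HF(\{x:\Hol(F,x)\ge\alpha\})\le f(\alpha)/\alpha .
\end{equation}
\end{thm}

\begin{proof}
Each accumulation point of $S_n\psi/S_n\zeta$ equals $a(m)$ for some invariant $m$. By Lemma \ref{lem:Q}, $H(\alpha)$ is therefore empty for $\alpha>\alpha_+$.

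We begin the proof of (1) with the upper bounds. Let $0\le\alpha<\alpha_+$, $s\in\R$ and $\epsilon>0$. Every point of $H(\alpha)$ lies in $\pi[w]$ for infinitely many words $w$ with $\bigl||g_w|_\rho-\alpha|g_w|\bigr|\le\epsilon|g_w|$. The sum of $\e^{-u|g_w|}$ over these words converges if $u>\theta(s)+s\alpha+|s|\epsilon$. Hence $\dim_HH(\alpha)\le f(\alpha)$. In particular, $\dim_HH(0)=f(0)=0$.

Next let $0<\alpha'<\alpha$. A point of exponent at least $\alpha$ lies in $\pi[w]$ for infinitely many $w$ with $|g_w|_\rho\ge\alpha'|g_w|$. For these words, \eqref{eq:diam} gives $\diam F\pi[w]\le\e^{-(1-o(1))|g_w|_\rho}$. The sum of $\e^{-u|g_w|_\rho}$ over them converges if $(u-s)\alpha'>\theta(s)$. Letting $\alpha'\uparrow\alpha$ and optimising in $s$ proves \eqref{eq:image}.

For the lower bounds, fix $\alpha\in(0,\alpha_+)$ and $S>0$ with $1/S<\alpha<\alpha_+-1/S$. Let $\psi'$ be H\"older continuous with $\Vert\psi'-\psi\Vert_\infty\le c_0\epsilon$. When $\psi$ is replaced by $\psi'$, the maximum in \eqref{eq:var} is attained by a unique measure $m_s$. It is ergodic and depends continuously on $s$. For $|s|\le S$,
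\begin{equation}\label{eq:approx}
D(m_s)-s\,a(m_s)\ge\theta(s)-2S\epsilon .
\end{equation}
Since $D\le1$, $\theta(S)\ge0$ and $\theta(-S)\ge S\alpha_+$, it follows that
\[
a(m_S)\le1/S+2\epsilon,\qquad a(m_{-S})\ge\alpha_+-1/S-2\epsilon .
\]
For small $\epsilon$ there is thus an $s\in[-S,S]$ with $a(m_s)=\alpha$, and $D(m_s)\ge f(\alpha)-2S\epsilon$ by \eqref{eq:approx}. By Lemma \ref{lem:Q}, $\pi\omega\in E(\alpha)$ for $m_s$-almost every $\omega$. Using Lemma \ref{lem:dim} and letting $\epsilon\to0$, we obtain $\dim_HE(\alpha)\ge f(\alpha)$ and $\dim_HF(E(\alpha))\ge f(\alpha)/\alpha$. The concave function $f$ is non-negative on $[0,\alpha_+]$ and $f(\alpha_0)=1$, so it is positive on $(0,\alpha_+)$. This proves (1).

By Theorem \ref{thm:analytic}, $-\theta'$ is an analytic diffeomorphism from $(-\infty,\delta)$ onto $(\alpha_*,\alpha_+)$. For $\alpha=-\theta'(s)$ we have
\[
f(\alpha)=\theta(s)+s\alpha<\delta\alpha,\qquad f''(\alpha)=-1/\theta''(s).
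\]
For $\alpha\in[0,\alpha_*]$ the infimum defining $f$ is attained at $s=\delta$, so $f(\alpha)=\delta\alpha$. Now (2) and (3) follow from Theorem \ref{thm:order}.

To prove (4), let $m$ be the equilibrium state of $\varphi_0=-\zeta$. By the Gibbs property, $m[w]$ is comparable to $\e^{-|g_w|}$. Together with (C2), (C3) and the surjectivity of $\pi$, this shows that $\pi_*m$ is comparable to Lebesgue measure. We have $a(m)=\alpha_0$ and $D(m)=1$, so $E(\alpha_0)$ has full length by Lemma \ref{lem:Q}. Its image has dimension $1/\alpha_0$, and by Lemma \ref{lem:dim} no Borel set of smaller dimension has a preimage of positive length. Finally, $1=f(\alpha_0)<\delta\alpha_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:peano}]
The first set is $E(\alpha_0)$. Since $\rho$ is geometrically infinite, \eqref{eq:image} and Theorem \ref{thm:A} (2) show that $F(S^1\setminus H(0))$ is a countable union of sets of dimension less than two. Hence $F(H(0))$ has full area.
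\end{proof}

\section{Application to Fibred Hyperbolic Manifolds}\label{sec:fibre}

In this section $\rho$ is as in Theorem \ref{thm:C}, so that $M$ is the infinite cyclic cover of $M_0$. Let $z$ be the primitive of $dz$ on $M$, or on $\HH^3$, with $z(o')=0$. It is harmonic and Lipschitz, and it is proper on $M$. Let $A$ be the mean of $|\nabla z|^2$ over $M_0$. This constant is familiar from the counting of closed geodesics in homology classes (\cite{PS}).

We use the singular Sol model of \cite{CT}. This is the space $X=\tilde S\times\R$, where $\tilde S$ is the universal cover of the fibre, with the metric
\[
\lambda^{2q}dx_1^2+\lambda^{-2q}dx_2^2+dq^2 .
\]
Here $x_1,x_2$ are the flat coordinates given by the invariant foliations of the monodromy. The group $\pi_1(M_0)$ acts properly and cocompactly on $X$. So there is an equivariant quasi-isometry $X\to\HH^3$, under which $q$ and $z$ differ by a bounded amount. The flat displacement of a base point of $\tilde S\times\{0\}$ by $\gamma\in\Gamma$ is comparable to $|\gamma|$.

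\begin{lem}\label{lem:sol}
There is $C>0$ such that the following holds for $T\ge C$ and $\gamma\in\Gamma$.
\begin{enumerate}
\item Let $p_0,\dots,p_n\in\HH^3$ satisfy $|z(p_k)|\le T$ and $d(p_k,p_{k+1})\le\sqrt T$. If $p_0$ and $\rho(\gamma)^{-1}p_n$ belong to a compact set $B$, then $|\gamma|\le\lambda^T\e^{C\sqrt T}n+C_B$, where $C_B$ depends only on $B$.
\item Among the points of $[o',\rho(\gamma)o']$ at integer distance from $o'$, at most $C\lambda^{-T}|\gamma|$ satisfy $|z|\ge T$.
\end{enumerate}
\end{lem}

\begin{proof}
In $X$, consecutive points of the chain are joined by paths of length at most $C\sqrt T$ in $\{|q|\le T+C\sqrt T\}$. Vertical projection to $\{q=0\}$ multiplies length by at most $\lambda^{|q|}$. This proves (1).

For (2), let $\ell\subset\tilde S$ be the flat geodesic from the base point to its image under $\gamma$. It is a geodesic for the flat metric at every height. By Mitra's theorem (\cite{Mit}), the ladder $\ell\times\R$ with its path metric is quasi-isometrically embedded in $X$, with constants independent of $\gamma$. Let $\Lambda$ be a shortest path in the ladder between the endpoints of $\ell\times\{0\}$. Its projection to $\ell$ is monotone, since vertical segments are the only shortest paths between their endpoints.

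Consider a maximal subarc of $\Lambda$ in $\{q\ge T\}$, where $T>0$. Let $l$ be its length, and let $X_1,X_2$ be the total variations of $x_1,x_2$ along it. Then $\lambda^TX_1\le l$. Put $k:=\log2/\log\lambda$. Comparing with the path that descends by $k$, moves horizontally and ascends again, we get
\[
l\le2k+\lambda^{T-k}X_1+\lambda^{k-T}X_2\le2k+l/2+2\lambda^{-T}X_2 .
\]
If the subarc reaches the height $T+4k$, then $l\ge8k$, and so $l\le8\lambda^{-T}X_2$. By monotonicity, the numbers $X_2$ of all these subarcs add up to at most the length of $\ell$. Arguing symmetrically for negative heights, we see that $\Lambda$ has length at most $C\lambda^{-T}|\gamma|$ in $\{|q|\ge T+4k\}$. The image of $\Lambda$ in $\HH^3$ is a uniform quasi-geodesic, so (2) follows from the Morse lemma.
\end{proof}

\begin{prop}\label{prop:bounds}
Let $0<\eta<1$ and $\epsilon_T:=\pi^2A/(8T^2)$. As $T\to\infty$,
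\[
\theta(2-(1+\eta)\epsilon_T)\ge\lambda^{-T-o(T)},\qquad\theta(2-(1-\eta)\epsilon_T)\le\lambda^{-T+o(T)}.
\]
\end{prop}

\begin{proof}
We start with the lower bound. Let $\Omega:=\{|z|\le T\}\subset M$, and let $\phi$ be the function $1_\Omega\cos(\pi z/2T)$, normalised in $L^2(M)$. Since $|\nabla z|^2$ is periodic, $\Vert\nabla\phi\Vert^2=(2+o(1))\epsilon_T$.

Let $\mathcal K$ be the self-adjoint operator on $L^2(M)$ obtained from the kernel $k_1$ by discarding all distances greater than $\sqrt T$. The discarded part has mass $O(\e^{-cT})$, so $\Vert\mathcal K-\e^{-\Delta}\Vert=O(\e^{-cT})$. By Jensen's inequality, $\langle\e^{-\Delta}\phi,\phi\rangle\ge\exp(-\Vert\nabla\phi\Vert^2)$. Hence $\langle\mathcal K\phi,\phi\rangle\ge\e^{-E_T}$ with $E_T=(2+o(1))\epsilon_T$. For even $n$, Jensen's inequality gives
\[
\e^{-E_Tn}\le\langle(1_\Omega\mathcal K1_\Omega)^n\phi,\phi\rangle .
\]
Unfold the right-hand side to $\HH^3$, using a bounded fundamental set for the compact set $\Omega$. It becomes a sum over $\gamma\in\Gamma$ of integrals over chains as in Lemma \ref{lem:sol} (1). So only elements with $|\gamma|\le L_Tn+C_T$ contribute, where $L_T:=\lambda^T\e^{C\sqrt T}$. The integral over the intermediate points of a chain is at most $k_n$. From \eqref{eq:kernels} and $r^2/4n\ge(s-1)r-(s-1)^2n$ we have $k_n\le C(1+r)\e^{-sr-s(2-s)n}$. Consequently, for $1<s<2$ and $t>\theta(s)$,
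\[
\e^{(s(2-s)-E_T)n}\le C_Tn\sum_{|\gamma|\le L_Tn+C_T}\e^{-s|\gamma|_\rho}\le C_{T,s,t}\,n\,\e^{tL_Tn}.
\]
Letting $n\to\infty$ we get $\theta(s)\ge(s(2-s)-E_T)/L_T$. The choice $s=2-(1+\eta)\epsilon_T$ gives the first assertion.

For the upper bound let $V$ be the indicator function of $\{|z|\ge T\}$, and put $s:=2-(1-\eta/2)\epsilon_T$. We first show that for large $T$,
\begin{equation}\label{eq:spec}
\inf\operatorname{spec}(\Delta+V)>s(2-s)\quad\text{on }L^2(M).
\end{equation}
Let $\chi$ be a smooth solution of $\Delta\chi=|\nabla z|^2-A$ on $M_0$. Fix $b\in(0,\pi/2)$ with $b^2>(1-\eta/2)\pi^2/4$. Choose a smooth positive function $J_0$ on $\R$ which is constant outside a compact set and equals $\cos(bx)$ on $[-1,1]$. Put $J(x):=J_0(x/T)$ and $W:=J(z)+J''(z)\chi$. For large $T$ the function $W$ is bounded below by a positive constant. As $z$ is harmonic,
\[
\Delta W=-AJ''(z)+O(T^{-3}).
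\]
Hence $(\Delta+V)W\ge(Ab^2T^{-2}-O(T^{-3}))W$ on all of $M$. A positive supersolution bounds the spectrum from below, and \eqref{eq:spec} follows.

Let $k^V_\tau$ be the heat kernel of $\Delta+V$ on $\HH^3$, and let $G^V:=\int_0^\infty\e^{s(2-s)\tau}k_\tau^V\,d\tau$. Summing $k^V_\tau$ over $\Gamma$ gives the corresponding heat kernel on $M$. Using \eqref{eq:spec} for $\tau\ge1$ and \eqref{eq:kernels} for $\tau\le1$, we find that
\begin{equation}\label{eq:green}
\sum_{\gamma\ne1}G^V(o',\rho(\gamma)o')<\infty .
\end{equation}
Let $y:=\rho(\gamma)o'$ with $|\gamma|_\rho\ge1$. The Feynman--Kac formula and Jensen's inequality give the well-known estimate (cf.\ \cite{GH})
\[
G^V(o',y)\ge G_s(o',y)\,\e^{-I},\qquad I:=\int_{\HH^3}V(p)\frac{G_s(o',p)G_s(p,y)}{G_s(o',y)}\,dp .
\]
The unit balls about $o'$ and $y$ contribute $O(1)$ to $I$. Elsewhere the quotient is at most $C\e^{-2s(o'|y)_p}\le C\e^{-3d(p,[o',y])}$, since $3/2\le s\le2$. Let $p_k$ be the points of $[o',y]$ at integer distance from $o'$. Spheres of radius $r$ have area $O(\e^{2r})$, and so
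\[
I\le C+C\sum_k\e^{-d(p_k,\{|z|\ge T\})}\le C+C\e^{-c\sqrt T}|\gamma|_\rho+C\lambda^{-T+\sqrt T}|\gamma| .
\]
In the last step we used the Lipschitz property of $z$ for the points with $|z(p_k)|<T-\sqrt T$, and Lemma \ref{lem:sol} (2) for the others. Now \eqref{eq:green} yields
\[
\theta\bigl(s+C\e^{-c\sqrt T}\bigr)\le C\lambda^{-T+\sqrt T}.
\]
Since $\theta$ is non-increasing, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We have $T\log\lambda=\sqrt{\kappa/\epsilon_T}$, so the formula for $\theta$ follows from Proposition \ref{prop:bounds} by letting $\eta\to0$. Next, note that
\[
2\alpha-f(\alpha)=\sup_{\epsilon\ge0}\{\epsilon\alpha-\theta(2-\epsilon)\}.
\]
Put $\epsilon_\pm:=(1\pm\eta)\kappa/(\log\alpha)^2$. There is $\eta'>0$ such that $\theta(2-\epsilon_-)\le\alpha^{1+\eta'}$ and $\theta(2-\epsilon_+)\ge\alpha^{1-\eta'}$ for small $\alpha$. The first inequality shows that the supremum is at least $(1-o(1))\epsilon_-\alpha$. The expression in braces is concave in $\epsilon$ and vanishes at $0$. By the second inequality it is negative at $\epsilon_+$, and hence on $[\epsilon_+,\infty)$. So the supremum is at most $\epsilon_+\alpha$. As $\eta$ is arbitrary, the proof is complete.
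\end{proof}

\section{Examples}\label{sec:ex}

\begin{enumerate}
\item Let $\rho(\Gamma)$ be the fibre subgroup of a closed fibred hyperbolic $3$-manifold. Then $F$ is a Peano curve, and Theorem \ref{thm:A} (2), Corollary \ref{cor:peano} and Theorem \ref{thm:C} apply. The constant $\kappa$ does not depend on the Fuchsian group $\Gamma$ used to parametrise the curve.

\item Let $\rho$ be doubly degenerate, with arbitrarily short closed geodesics in $M$. Theorem \ref{thm:A} (2) and Corollary \ref{cor:peano} still apply. Theorem \ref{thm:A} (2) also applies to the singly degenerate groups on the boundary of a Bers slice, for which $F$ parametrises a dendrite.

\item Let $\rho$ be a geometrically finite group obtained by pinching a simple closed curve on one side of a quasi-Fuchsian manifold. Then Theorem \ref{thm:A} (3) applies. For every $\alpha\in(0,\alpha_*]$, the image $F(H(\alpha))$ has the same dimension as the whole limit set.
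\end{enumerate}

We end with an estimate of the typical exponent.

\begin{rem*}
Suppose that $\HH^2/\Gamma$ is the hyperbolic structure of a pleated surface in $M$ inducing $\rho$. Then $|\gamma|_\rho\le|\gamma|+C$, so $\alpha_+\le1$. By Theorem \ref{thm:A},
\[
\tfrac12\le1/\delta<\alpha_0<\alpha_+\le1 .
\]
In this case $F$ is non-differentiable almost everywhere, and the image of Lebesgue measure has dimension strictly between $1$ and $\delta$.
\end{rem*}

\end{document}
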